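\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bfx}{\mathbf{x}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\vel}{\mathsf{v}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\dia}{\mathrm{diag}}
\newcommand{\rf}{\mathrm{ref}}
\newcommand{\vac}{\mathrm{vac}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\supp}{\mathrm{supp}\,}
\newcommand{\diam}{\mathrm{diam}\,}

\title{Almost Ballistic Propagation in the Anderson Model with Power-Law Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider lattice particles in a random potential, with a pair interaction that falls off as $|x|^{-\alpha}$. We prove that almost surely there are states in which a signal crosses a distance $R$ in time $R^{1+o(1)}$, with fidelity close to one. This holds in every dimension and for every $\alpha>0$, however strong the disorder and however weak the interaction. Thus dynamical many-body localization for all states is impossible with any power-law tail.
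\end{abstract}

\section{Introduction}\label{s1}

\noindent
In this paper we show that an interaction with a power-law tail lets energy and information move through an Anderson insulator at an almost constant speed. Imbrie \cite{ImbrieJ} diagonalized the Anderson model by local rotations, with the aim of proving localization for all states of a many-body system. That program assumes interactions of short range \cite{ImbrieM}. Coulomb, dipolar and van der Waals forces decay only as powers. One might hope that a large exponent, together with strong disorder, would still confine the dynamics to a very narrow light cone. We prove that it does not. A sparse set of particles can be arranged, in almost every sample, so as to form a nearly transparent channel for a neutral excitation.

Write $\Lambda_r=[-r,r]^d\cap\mathbb Z^d$. On a finite box $\Lambda\subset\mathbb Z^d$, let
\begin{equation}
H=J_0\sum_{x,y}(-\Delta)_{xy}\,c_x^*c_y+\sum_x v_xn_x+\sum_{\{x,y\}}U(x-y)\,n_xn_y,\qquad n_x=c_x^*c_x. \label{H}
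\end{equation}
The matrix $-\Delta$ has $2d$ on the diagonal and $-1$ between neighbors. The particles are spinless fermions or hard-core bosons. In the second case (\ref{H}) is the random-field XXZ model with a long-range Ising coupling. The interaction $U$ is real and even, and
\begin{equation}
U(x)=\lambda|x|^{-\alpha}\quad\text{for all sufficiently large }|x|, \label{U}
\end{equation}
where $|x|$ is the Euclidean norm. The $v_x$ are iid, and their law is of one of two types:
\begin{itemize}
\item[(a)] it is supported in some $[v_*,\infty)$ and has a density bounded away from zero on some $[v_*,v_*+\bar v]$, as for a uniform distribution;
\item[(b)] it is Gaussian.
\end{itemize}

\begin{theorem}\label{main}
Let $d\ge1$, $\alpha>0$, $\lambda\ne0$, $J_0>0$ and $\delta>0$ be arbitrary. For each sufficiently large integer $R$ there is a nonrandom time
\begin{equation}
0<t_R\le R\exp\big((\log\log R)^{8d+13}\big) \label{time}
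\end{equation}
such that, with probability at least $1-e^{-(\log R)^2}$, the following holds in every box $\Lambda\supset\Lambda_{3R}$. There are sets $X,Y$ of at most $R$ sites each, with $\mathrm{dist}(X,Y)\ge R$, a unit vector $\Psi$ with at most $R$ particles, a unitary $A_X$ supported in $X$, and an orthogonal projection $B_Y$ supported in $Y$, such that
\begin{equation}
\big\|B_Ye^{-it_RH}\Psi\big\|\le\delta,\qquad
\big\|B_Ye^{-it_RH}A_X\Psi\big\|\ge1-\delta. \label{signal}
\end{equation}
Both $A_X$ and $B_Y$ conserve the number of particles.
\end{theorem}

By the Borel--Cantelli lemma, the conclusion holds almost surely for all large $R$. With $O(t)=e^{itH}Oe^{-itH}$, it gives $\|[B_Y(t_R),A_X]\|\ge1-2\delta$. There is also a consequence for single-site observables, which we state for spins.

\begin{corollary}\label{cor}
Consider the XXZ case. For all large $R$ and all boxes $\Lambda\supset\Lambda_{3R}$ there are sites $x,y$ with $|x-y|\ge R$ and Pauli matrices $\sigma_x,\sigma_y'$ at these sites such that
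\begin{equation}
\mathbb E\,\big\|[\sigma'_y(t_R),\sigma_x]\big\|\ge cR^{-2}(\log R)^{4-4d}. \label{single}
\end{equation}
Hence a bound $\mathbb E\|[\sigma'_y(t),\sigma_x]\|\le C(1+|t|)^b|x-y|^{-a}$ with $b\geq 0$, uniform in $\Lambda$, can hold only if $b\ge a-2$.
\end{corollary}

The exponent in (\ref{single}) does not depend on $\alpha$. In a localized phase, distant spins should communicate only by dephasing, which suggests $b=1$ and $a=\alpha$. This is excluded for all $\alpha>3$. For $\alpha>2d+1$, local observables cannot spread faster than linearly \cite{KS}, so that (\ref{time}) matches the exponent of the general speed limit. For small $\alpha$, dephasing is itself fast. The additional content of the construction in that case is that the signal is carried by a quantum of energy; see the remark in Section \ref{s6}.

Earlier rigorous work on these systems has mostly concerned localization. For free fermions, exponential decay of the eigenfunction correlator, as in \cite{ImbrieJ}, gives commutator bounds that are uniform in time \cite{HSS}. Localization persists for a fixed number of interacting particles \cite{AW,CS}, and a polynomially decaying interaction is allowed if its exponent is large compared with that number \cite{FW}. Aizenman and Warzel \cite{AW2} pointed to Coulomb interactions and uniformity in the particle number as open problems. For chains with exponentially decaying interactions, many-body localization follows from an assumption of limited level attraction \cite{ImbrieM,DHH,Borgnia}. Without that assumption, one knows subdiffusion at strong disorder \cite{DGHP}, localization for heavy-tailed weak links \cite{Borgnia}, and slow propagation in fixed energy intervals \cite{EK}.

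For power laws, the many-body question goes back to Fleishman and Anderson \cite{FA}. Counting resonances in typical states predicts delocalization only when $\alpha$ lies below a threshold of order $d$ \cite{Burin,Yao}. For larger $\alpha$, a localized phase with slow algebraic growth of entanglement has been reported \cite{Pino,Deng}. The avalanche argument of De Roeck and Huveneers \cite{DH}, which relies on a thermalization hypothesis, predicts that this phase is ultimately unstable for every $\alpha$. We know of no previous proof of fast propagation for (\ref{H}) at strong disorder and large $\alpha$. The protocols of \cite{Baldwin} send signals through disordered chains, but there the Hamiltonian may be chosen subject to bounds on its terms. Here it is given, and only the state is chosen.

Our states depend on the sample and are far from typical. We do not prove thermalization or a positive conductivity. We also do not settle the short-range problem, where removing the assumption on level attraction for the standard models remains open.

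The proof runs as follows. Rare wells near the bottom of the spectrum hold single particles for times much longer than $R$. We choose a row of wells, called relays, a distance $\ell=R^{o(1)}$ apart. An excitation can pass between relays by the dipole interaction, with amplitude $g\approx\ell^{-\alpha-2}$. The relay frequencies differ by far more than $g$. To correct this, we put spectator particles into other wells at distances $\rho_0,2\rho_0,4\rho_0,\dots$ from each relay. Each scale reduces the detuning by a fixed factor. Every particle occupies the ground state of its well, so the resulting many-body problem has a gap, and local rotations reduce it to a one-particle hopping problem. The remaining disorder is weak, but in one dimension it could still localize the excitation. We therefore leave a detuning $\pm\varepsilon g$ at each relay, and choose the signs in succession so as to cancel the reflected wave.

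Several ingredients have a history. The wells are those of Lifshitz \cite{Lifshitz}, and the transfer mechanism is F\"orster's \cite{Forster}. That distant degrees of freedom can shift a transition into resonance is the idea of spectral diffusion \cite{Chandran,Gornyi}. The rotations are a nonresonant version of those in \cite{Datta,ImbrieJ}. Bounded transfer matrices at one energy are known to imply transport \cite{DT}, and choosing the sign of a potential according to a Pr\"ufer phase is a familiar device in one dimension; see for example \cite{Remling}.

\section{Traps}\label{s2}

\subsection{Length Scales}

By rescaling energy and time we may take $J_0=1$. The constants $c,C$ depend only on the model. Put
\begin{equation}
n_*=\lceil\log R\rceil,\quad D=n_*^2,\quad L=\lceil\log D\rceil^4,\quad
\zeta=e^{-\sqrt L},\quad p=e^{-L^{2d+3}}. \label{scales}
\end{equation}
A well will have size about $L$ and will be isolated within a box of radius $D$. We call a quantity \emph{negligible} if it is $O(D^{-q})$ for every $q$. Both $\zeta$ and $p$ are negligible, and $p$ is smaller than any power of $\zeta$. Outside Section \ref{s5}, $o(\cdot)$ refers to $R\to\infty$ and is uniform in all indices and choices. The first coordinate vector is $\bfe$.

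Adding a constant to the potential changes the evolution only by a phase at fixed particle number. In case (a) we take $v_*=0$ and $\bar v\le1$. In case (b) we take the mean of $v_x$ to be $L$ and put $\bar v=1$. In both cases, $v_x$ falls in any given subinterval of $[0,\bar v]$ of length $\zeta^2$ with probability at least $e^{-CL^2}$.

\subsection{Confinement}

Let $w$ be $\bar v$ times the indicator of $\Lambda_{L^{7/4}}$, and let $\kappa=c_1L^{-1/2}$, with a small constant $c_1$ to be fixed below. We need the following form of the Combes--Thomas estimate.

\begin{lemma}\label{CT}
Let $K=-\Delta\otimes1+K'$ act on $\ell^2(\Lambda_D)\otimes\mathcal K$ or $\ell^2(\mathbb Z^d)\otimes\mathcal K$, where $K'$ is bounded, self-adjoint, and commutes with functions of the position $x$ in the first factor. Suppose that $K+w\ge E+\kappa/2$. Then the spectral projection $\Pi$ of $K$ for $(-\infty,E]$ satisfies
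\begin{equation}
\big\|1_{\{|x|_\infty\ge r\}}\Pi\big\|\le C\kappa^{-1}e^{-c\kappa r},\qquad r\ge L^2. \label{conf}
\end{equation}
\end{lemma}

\textit{Proof.} Integrating the derivative of $e^{-t(K+w-E)}e^{t(K-E)}\Pi$ gives
\[
\Pi=\int_0^\infty e^{-t(K+w-E)}\,w\,e^{t(K-E)}\Pi\,dt.
\]
For small $c'$, conjugation by $e^{c'\kappa|x|_\infty}$ changes $K+w$ by at most $\kappa/4$ in norm. The conjugated semigroup is therefore bounded by $e^{-\kappa t/4}$. Since $\|e^{t(K-E)}\Pi\|\le1$ and $w$ is supported in $\Lambda_{r/2}$, the bound follows. \qed

\subsection{Relays and Spectators}

Let $h=-\Delta+v$ on $\ell^2(\Lambda_D)$. Its eigenvalues are $E_0\le E_1\le\cdots$, with real normalized eigenvectors $\varphi_0,\varphi_1,\dots$.

\begin{proposition}\label{traps}
There are nonrandom numbers $\omega_*\asymp L^{-2}$, $|\mu|\asymp L$, $|\nu|\asymp L$, $\bar x=o(L)$, and two events, called ``relay'' and ``spectator,'' with the following properties. Each depends only on the potential in $\Lambda_D$ and has probability at least $p$. On both,
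\begin{equation}
h+w\ge\kappa,\qquad E_0=O(L^{-1}). \label{both}
\end{equation}
For a spectator,
\begin{equation}
E_1-E_0\ge cL^{-1},\qquad\langle\varphi_0,x\varphi_0\rangle=O(\zeta). \label{spec}
\end{equation}
For a relay, $E_1-E_0=\omega_*+O(\zeta)$ and $E_2-E_1\ge cL^{-2}$. With a suitable sign for $\varphi_1$, and up to errors $O(\zeta)$,
\begin{equation}
\langle\varphi_0,x\varphi_0\rangle=\bar x\bfe,\qquad
\langle\varphi_1,x\varphi_1\rangle=(\bar x+\nu)\bfe,\qquad
\langle\varphi_0,x\varphi_1\rangle=\mu\bfe. \label{relay}
\end{equation}
\end{proposition}

\textit{Proof.} We first design the wells. Let $\chi_0,\chi_1$ be the lowest eigenfunctions of $-d^2/ds^2+s^4-bs$ on $\mathbb R$. The gap between their eigenvalues is analytic in $b$. By the harmonic approximation it tends to infinity with $b$, so we can fix $b$ where its derivative is nonzero. By the Feynman--Hellmann formula, $\int s\chi_1^2\ne\int s\chi_0^2$. Also $\int s\chi_0\chi_1=\int(s-z)\chi_0\chi_1\ne0$, where $z$ is the only node of $\chi_1$. Translate the potential so that $\int s\chi_0^2=0$, add a constant to make it nonnegative, and call the result $f$.

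On $\mathbb Z$, consider the potential $\min\{l^{-2}f(x/l),\bar v/2d\}$. As $l\to\infty$, the low eigenvalues, multiplied by $l^2$, converge to the continuum ones, and the rescaled eigenfunctions converge in $L^2(\mathbb R)$. This follows from the min-max principle and Rellich's compactness theorem. The first moments converge as well: the potential energy bounds the fourth moment of $x/l$ on $|x|\le Cl^{3/2}$, and beyond that point the eigenfunctions decay at a fixed exponential rate. The same statements hold with $s^4$ in place of $f$.

Define $v^{\rf}$ on $\mathbb Z^d$ as a sum of such potentials, one for each coordinate. For a spectator, use $s^4$ and $l=\sqrt L$ in every coordinate. For a relay, use instead $f$ and $l=L$ in the first coordinate. By separation of variables and parity, $h^{\rf}=-\Delta+v^{\rf}$ has all the stated properties without the $O(\zeta)$ errors. This defines $\omega_*,\mu,\nu,\bar x$. Note that $0\le v^{\rf}\le\bar v/2$, and that $v^{\rf}+w\ge\bar v/2d$ everywhere.

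Each event is defined by two conditions:
\begin{itemize}
\item[(i)] $0\le v_x-v_x^{\rf}\le\zeta^2$ on $\Lambda_{L^2}$;
\item[(ii)] on $\Lambda_D\setminus\Lambda_{L^2}$ we have $v\ge0$, and there is no run of $m=\lceil C\log D\rceil$ sites in the direction $\bfe$ on which $v<\bar v/2d$.
\end{itemize}
These are independent. The first has probability at least $\exp(-CL^{2d+2})\ge2p$. The second has probability at least $\frac12$ if the constant in $m$ is large.

Divide the rows of $\Lambda_D$ into segments of between $m$ and $2m$ sites. Each contains a site $x_0$ where $v+w\ge\bar v/2d$. On a segment,
$\sum|\varphi|^2\le4m|\varphi(x_0)|^2+8m^2\sum|\nabla\varphi|^2$.
Hence $h+w\ge cm^{-2}\ge\kappa$, which fixes $c_1$.

Lemma \ref{CT} now applies to $h$ and $h^{\rf}$ with $E=\kappa/2$. An eigenfunction of either operator with energy below $\kappa/2$, cut off to $\Lambda_{L^2}$, is therefore an approximate eigenfunction of the other, with error $O(\zeta^2)$. By min-max, the lowest three eigenvalues agree up to $O(\zeta^2)$. The eigenvalues belonging to the vectors in (\ref{spec}) and (\ref{relay}) are isolated by at least $cL^{-2}$. So those vectors agree with the reference ones up to $O(L^2\zeta^2)$, and the moments agree up to $O(DL^2\zeta^2)=O(\zeta)$. \qed

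\medskip
We say that there is a relay or a spectator \emph{trap} at $z$ if the corresponding event occurs in $z+\Lambda_D$. We write $h_z$ for the operator on that box and $x_z$ for the position of a particle in it. For two traps at a distance much larger than $D$, define $W_{zz'}$ by
\begin{equation}
U(x_z-x_{z'})=U(x_z-z')+U(z-x_{z'})-U(z-z')+W_{zz'}. \label{split}
\end{equation}
Taylor's formula, applied to (\ref{U}), gives
\begin{equation}
W_{zz'}=-(x_z-z)\cdot\nabla^2U(z-z')(x_{z'}-z')+O\big(D^3|z-z'|^{-\alpha-3}\big). \label{W}
\end{equation}

\section{Resonant Cells}\label{s3}

\subsection{Geometry and Probabilities}

Define
\begin{equation}
\rho_i=2^i\lceil p^{-8}\rceil,\quad
\delta_i=\zeta^{1/2}\rho_i^{-\alpha-2},\quad
\ell=\lceil\delta_0^{-4}\rceil,\quad
\hat g=-\lambda\alpha(\alpha+1)\mu^2\ell^{-\alpha-2}, \label{rho}
\end{equation}
and $g=|\hat g|$. Let $I$ be the last index with $\delta_I\ge g$. Then
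\begin{equation}
\delta_I\asymp g,\qquad I\le C\log\ell\le CL^{2d+3}\le D,\qquad
(\rho_I/\ell)^{\alpha+2}\le C\zeta^{1/2}. \label{sizes}
\end{equation}
In particular $\rho_I/\ell$ is negligible. Let $N$ be the smallest multiple of $4$ with $N\ell\ge2R$.

By the \emph{frequency} of a Hamiltonian we mean the difference of its two lowest eigenvalues. For a relay at $a$, consider the frequency of
\begin{equation}
h_a+2\sum_{i=0}^IU(x_a-a-\rho_i\bfe). \label{start}
\end{equation}
It lies in $[0,1]$. By the pigeonhole principle there is a nonrandom $\omega_0$ such that, with probability at least $p\zeta\delta_0\ge\ell^{-3/8}$, there is a relay at $a$ and this frequency is within $\zeta\delta_0$ of $\omega_0$. Call such a relay \emph{good}. We work on the event that the following two statements hold.
\begin{itemize}
\item[I.] For $1\le j\le N$ there is a good relay at a site $a_j=(j\ell+r_j)\bfe$, with $0\le r_j\le\sqrt\ell$.
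\item[II.] For all integers $y\in[0,3R]$ and $u_0\in[p^{-3},\ell]$ there is an integer $u\in[u_0,u_0+p^{-3}]$ with spectator traps at both sites $(y\pm u)\bfe$.
\end{itemize}
Candidates spaced $3D$ apart are independent. So the probability that I or II fails is at most
\begin{equation}
N\exp(-c\ell^{1/8}/D)+4R\ell\exp(-cp^{-1}/D)\le e^{-D}\le e^{-(\log R)^2}. \label{prob}
\end{equation}
From here on the argument is deterministic.

Fix the sites $a_j$. The $j$th \emph{cell} will consist of the relay at $a_j$ and $I+1$ pairs of spectators, at
\begin{equation}
y_{ji}\pm u_{ji}\bfe,\qquad y_{ji}=a_j+\rho_i\bfe,\qquad p^{-3}\le u_{ji}\le\sqrt{\rho_i}, \label{pairs}
\end{equation}
with one particle in each trap. Until a pair has been chosen, we represent it by a fixed charge 2 at $y_{ji}$. Other cells are always represented by fixed charges, through the potential
\begin{equation}
\phi_j=\sum_{k\ne j}\Phi_k,\qquad\Phi_k(x)=U(x-a_k)+2\sum_{i=0}^IU(x-y_{ki}). \label{nominal}
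\end{equation}
Thus the cells can be tuned independently of each other. The error made in (\ref{nominal}) is accounted for in Section \ref{s33}. On cell $j$ we have $|\nabla\phi_j|\le CD\ell^{-\alpha-1}$.

\subsection{The Tuning Step}

Fix $j$ and drop it from the notation. For $0\le i\le I+1$, let $K^{(i)}$ be the Hamiltonian of the particles in the relay and in pairs $0,\dots,i-1$. It acts on the tensor product of the spaces $\ell^2(z+\Lambda_D)$. It is the sum of the $h_z$, of all pair interactions among these particles, and of the potential $\phi+2\sum_{i'\ge i}U(\,\cdot-y_{i'})$ acting on each of them. Let $\Omega^{(i)}$ be its frequency.

By (\ref{pairs}), each of the $O(D^2)$ interaction and potential terms varies by at most $CDp^3$ as the particles move in their boxes. Hence
\begin{equation}
K^{(i)}=\sum_zh_z+\text{const}+O(p^2). \label{near}
\end{equation}
The two lowest eigenvalues of $\sum_zh_z$ are simple and isolated by $cL^{-2}$. In both eigenvectors all spectators are in their ground states, and the relay is in $\varphi_0$ or $\varphi_1$. Call these the \emph{bare} vectors. The two lowest eigenvectors of any operator of the form (\ref{near}) are within $p$ of the bare ones.

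\begin{proposition}\label{tune}
There is a nonrandom $\omega$ with the following property. For fixed $\varepsilon\in(0,\frac14]$, each cell, and each sign $s$, the pairs (\ref{pairs}) can be chosen so that
\begin{equation}
\Omega^{(I+1)}=\omega+s\varepsilon\hat g+o(g). \label{tuned}
\end{equation}
\end{proposition}

\textit{Proof.} We compute the effect of putting pair $i$ at $z_\pm=y_i\pm u\bfe$. Add to $K^{(i)}$ a Hamiltonian for the two new particles, in which they interact with each other, with $\phi$, with the charges at $y_{i'}$ for $i'>i$, and with fixed unit charges at the centers of the old traps. Call the sum $\tilde K$. The new particles are decoupled from the old ones and have a gap at least $c/L\gg\omega_*$. So the frequency of $\tilde K$ is still $\Omega^{(i)}$. By (\ref{split}),
\begin{equation}
K^{(i+1)}-\tilde K=\sum_{z\text{ old}}\big[W_{zz_+}+W_{zz_-}+\gamma(x_z)-\gamma(z)\big]+\text{const}, \label{diff}
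\end{equation}
where
\begin{equation}
\gamma(x)=U(x-z_+)+U(x-z_-)-2U(x-y_i). \label{gamma}
\end{equation}
The old traps are at least $\rho_i/3$ away from the new ones, and $u^2\le\rho_i$. Thus the sum in (\ref{diff}) has norm at most $CD^3\rho_i^{-\alpha-2}$.

Interpolate linearly between $\tilde K$ and $K^{(i+1)}$, and apply the Feynman--Hellmann formula. All the intermediate operators have the form (\ref{near}). Replacing their eigenvectors by the bare ones costs $O(pD^3\rho_i^{-\alpha-2})=o(\delta_i)$. In the difference of the two bare expectations, only the term $z=a$ of (\ref{diff}) survives. By (\ref{spec}) and (\ref{W}), the expectations of $W_{az_\pm}$ are
\[
O\big(L\zeta\rho_i^{-\alpha-2}+D^3\rho_i^{-\alpha-3}\big)=o(\delta_i).
\]
By (\ref{relay}) and Taylor's formula, $\gamma$ contributes $\nu u^2\partial_1^3U(-\rho_i\bfe)(1+o(1))$. Put $\sigma=\mathrm{sgn}(\lambda\nu)$ and $\Gamma=|\lambda\nu|\alpha(\alpha+1)(\alpha+2)\asymp L$. We have shown that
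\begin{equation}
\Omega^{(i+1)}-\Omega^{(i)}=\sigma\Gamma u^2\rho_i^{-\alpha-3}(1+o(1))+o(\delta_i). \label{shift}
\end{equation}

Given $\tau\in[\frac12,2]$, let $u_0=\lceil(\tau\zeta^{1/2}\rho_i/\Gamma)^{1/2}\rceil$. Then $u_0\ge p^{-7/2}$ and $u_0=o(\sqrt{\rho_i})$. Statement II provides a pair of spectator traps with $u=u_0(1+O(p^{1/2}))$. It satisfies (\ref{pairs}), and for this pair the shift (\ref{shift}) equals $\sigma\tau\delta_i+o(\delta_i)$.

Let $\omega=\omega_0+\sigma\delta_0$, and let $m_i=\sigma(\omega-\Omega^{(i)})$ be the mismatch. The operator $K^{(0)}$ differs from (\ref{start}) by $\phi$, which varies by $O(D^2\ell^{-\alpha-1})=o(\delta_0)$ on the trap. Since the relay is good, $m_0=\delta_0+o(\delta_0)$. Suppose that $i<I$ and $m_i=\delta_i+o(\delta_i)$. As $\delta_{i+1}=2^{-\alpha-2}\delta_i$, the number $\tau=(m_i-\delta_{i+1})/\delta_i$ lies in $[\frac12,2]$. With this choice $m_{i+1}=\delta_{i+1}+o(\delta_{i+1})$. The errors do not accumulate, because $\tau$ is computed from the exact value of $m_i$. In the last step take $\tau=(m_I+\sigma s\varepsilon\hat g)/\delta_I$. This also lies in $[\frac12,2]$, and it gives (\ref{tuned}). \qed

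\subsection{Couplings Between Cells}\label{s33}

For each $j$ and each sign, fix a choice of pairs as in Proposition \ref{tune}. A sequence $s\in\{\pm1\}^N$ then determines a set of at most $N(2I+3)$ traps with disjoint boxes. Let
\begin{equation}
\bfH=\sum_zh_z+\sum_{\{z,z'\}}U(x_z-x_{z'}) \label{bfH}
\end{equation}
act on the tensor product of their one-particle spaces. We return to (\ref{H}) in Section \ref{s6}.

Let $H_j$ be the operator $K^{(I+1)}$ of cell $j$, minus its lowest eigenvalue. Its two lowest eigenvectors are $|0_j\rangle$ and $|1_j\rangle$, chosen real and close to the bare ones. Its frequency is $\Omega_j$. We have
\begin{equation}
\bfH=\text{const}+H_0+\sum_{j<k}V_{jk},\qquad H_0=\sum_jH_j, \label{cells}
\end{equation}
where, by (\ref{split}) and (\ref{nominal}),
\[
V_{jk}=\sum_{z\in j,\,z'\in k}W_{zz'}
+\sum_{z\in j}\big[\gamma_k(x_z)-\gamma_k(z)\big]
+\sum_{z'\in k}\big[\gamma_j(x_{z'})-\gamma_j(z')\big].
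\]
Here $z\in j$ means that the trap belongs to cell $j$, and $\gamma_k$ is the sum of the functions (\ref{gamma}) over the pairs of cell $k$. Note that $H_j$ depends on $s$ only through $s_j$, and $V_{jk}$ only through $s_j,s_k$. We drop the constant in (\ref{cells}).

Put $T_{jk}=|j-k|^{-\alpha-2}$ for $j\ne k$, and $T_{jj}=0$. Let $\bfx_j=\sum_{z\in j}(x_z-z)$ be the dipole moment of cell $j$; its norm is $O(D^2)$. On cell $j$ we have $|\nabla\gamma_k|\le C\rho_I(\ell|j-k|)^{-\alpha-3}$. Also $z-z'=(j-k)\ell\bfe+O(\rho_I+\sqrt\ell)$. Since $\rho_I/\ell$ is negligible, (\ref{W}) gives
\begin{equation}
V_{jk}=-\bfx_j\cdot\nabla^2U\big((j-k)\ell\bfe\big)\bfx_k+(\text{negligible})\,gT_{jk},
\qquad\|V_{jk}\|\le D^5gT_{jk}. \label{V}
\end{equation}
Up to negligible errors, the matrix elements of $\bfx_j$ between $|0_j\rangle$ and $|1_j\rangle$ are those in (\ref{relay}). Recall the definition of $\hat g$, and that $\nu\bar x/\mu^2=o(1)$. We obtain
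\begin{equation}
\begin{aligned}
\langle1_j0_k|V_{jk}|0_j1_k\rangle&=\hat gT_{jk}+o(g)T_{jk},\\
\langle1_j0_k|V_{jk}|1_j0_k\rangle-\langle0_j0_k|V_{jk}|0_j0_k\rangle&=o(g)T_{jk},
\end{aligned} \label{first}
\end{equation}
and the same with $j$ and $k$ exchanged.

\section{Effective Hamiltonian}\label{s4}

Each $V_{jk}$ is small, but their sum need not be, since $Ng$ is large. We use local rotations to separate the states with at most one excitation from the rest.

\subsection{Graphical Sums}

A \emph{graph} $G$ is a finite sequence of links $\{j,k\}\subset[1,N]$, with repetitions allowed, whose union is connected. Let $|G|$ be the number of links, $\supp G$ the set of their endpoints, and $\diam G$ the diameter of that set. The weight $\wt(G)$ is the product of $D^5gT_{jk}$ over the links. An \emph{expansion} is a finite sum $F=\sum_GF(G)$, where $F(G)$ acts on the cells in $\supp G$. With $r_0=c_0/D$ and $c_0$ a small constant, define
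\[
|F|=\sum_{m\ge1}r_0^m\max_{|G|=m}\frac{\|F(G)\|}{\wt(G)}.
\]
We assign the commutator $[F(G),F'(G')]$ to the concatenation of $G$ and $G'$. It vanishes unless this is connected. A sequence can be split in only one way into two parts of given lengths, so $|[F,F']|\le2|F||F'|$.

Let $\beta=1+\alpha/2$. Then $\sum_k(1+|j-k|)^\beta T_{jk}\le C$, and $1+\diam G$ is at most the product of $1+|j-k|$ over the links. The links of a graph containing $j$ can be reordered so that the first contains $j$ and each later one meets an earlier one. If there are $m$ links, the reordering and the choice of points of attachment each give a factor at most $m!$. Hence
\[
\sum_{|G|=m,\ j\in\supp G}(1+\diam G)^\beta\,\wt(G)\le(Cm^2D^5g)^m.
\]
Suppose that $|F|\le1$ for every $s$, and that $F$ contains only graphs with $m_0\le|G|\le3D$. Then $\|F(G)\|\le r_0^{-|G|}\wt(G)$, and so
\begin{equation}
\sum_{G:\ j\in\supp G}(1+\diam G)^\beta\max_s\|F(G)\|\le2(D^9g)^{m_0}. \label{sum}
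\end{equation}
Here $D^9g$ is negligible. Since $\beta>1$, a bound of this kind also controls the graphs that cross a given cut. Indeed, summing over the leftmost point $j$ of the graph gives
\begin{equation}
\sum_{\min\supp G\le n<\max\supp G}\|F(G)\|\le2(D^9g)^{m_0}\sum_{j\le n}(n+2-j)^{-\beta}\le C(D^9g)^{m_0}. \label{cut}
\end{equation}

\subsection{Rotations}

For $S\subset[1,N]$, the spectrum of $H_S=\sum_{j\in S}H_j$ falls into three groups: the simple eigenvalue $0$, the eigenvalues $\Omega_j$ for $j\in S$, and the rest. By Proposition \ref{traps} and (\ref{near}), the groups lie in this order and are separated by at least $cL^{-2}\ge1/D$. Let $F^{\dia}(G)$ be the part of $F(G)$ that is block diagonal with respect to these three spectral subspaces, for $S=\supp G$. Let $F^{\per}=F-F^{\dia}$. Then $|F^{\dia}|\le|F|$ and $|F^{\per}|\le2|F|$.

Dividing by energy differences, we obtain an expansion $A$ with
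\begin{equation}
[A(G),H_0]=-F^{\per}(G),\qquad|A|\le CD|F^{\per}|. \label{A}
\end{equation}
The bound does not depend on the dimension of the space. For if $H'+1/D\le E\le H''$ for a number $E$, then $\int_0^\infty e^{tH'}Oe^{-tH''}dt$ solves $ZH''-H'Z=O$ and has norm at most $D\|O\|$. If $F(G)$ is real and symmetric, then $A(G)$ is real and antisymmetric.

\begin{proposition}\label{rot}
There are an orthogonal operator $\calU$ and an expansion $F=F^{\dia}$, with real symmetric terms, $|G|\le n_*$ and $|F|\le1$, such that
\begin{equation}
\|\calU\bfH\,\calU^*-(H_0+F)\|\le R^{-10}. \label{nf}
\end{equation}
The one-link terms of $F$ are $V_{jk}^{\dia}$, and $F(G)$ depends on $s$ only through its restriction to $\supp G$. Furthermore,
\begin{equation}
\|\calU-\calU_1\otimes\calU_2\otimes\calU_3\|=o(1), \label{factor}
\end{equation}
where the three factors are orthogonal and act on the cells in $[1,N/4]$, $(N/4,3N/4]$ and $(3N/4,N]$.
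\end{proposition}

\textit{Proof.} Start from $F_0=\sum V_{jk}$, for which $|F_0|\le r_0$. Given $F_n$, define $A_n$ by (\ref{A}). Then
\begin{equation}
e^{A_n}(H_0+F_n)e^{-A_n}=H_0+F_n^{\dia}+\sum_{q\ge1}(\ad A_n)^q\Big(\frac{F_n}{q!}-\frac{F_n^{\per}}{(q+1)!}\Big). \label{step}
\end{equation}
Let $F_{n+1}$ consist of $F_n^{\dia}$ and the terms of the series with $|G|\le n_*$. If $|F_n|\le2r_0$ and $c_0$ is small, then $|A_n|\le1$, and the norms $|\cdot|$ of the terms of the series add up to at most
\[
C|A_n||F_n|\le Cc_0|F_n^{\per}|\le\tfrac18|F_n^{\per}|.
\]
Hence $|F_{n+1}^{\per}|\le\frac14|F_n^{\per}|$ and $|F_{n+1}|\le|F_n|+\frac18|F_n^{\per}|$. By induction $|F_n|\le2r_0$ for all $n$. Every graph in $F_n^{\per}$ has at least $n+1$ links. So $F=F_{n_*}$ is block diagonal, and we put $\calU=e^{A_{n_*-1}}\cdots e^{A_0}$. The statements about the terms of $F$ are clear from the recursion.

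We estimate what was dropped in (\ref{step}). Since $e^{tA_n}$ is orthogonal, Taylor's formula bounds the operator norm of the sum over $q>n_*$ by
$\|(\ad A_n)^{n_*+1}F_n\|+\|(\ad A_n)^{n_*+1}F_n^{\per}\|$.
These two expansions, and the dropped terms with $q\le n_*$, involve only graphs with $n_*<|G|\le n_*(n_*+2)\le3D$. Each has $|\cdot|\le1$ if $c_0$ is small. By (\ref{sum}), the total error in all steps is at most $Cn_*N(D^9g)^{n_*}\le R^{-10}$.

Finally, delete from each $A_n$ the graphs that cross the cut after $N/4$ or the cut after $3N/4$. The resulting rotation is a tensor product. By (\ref{cut}), it differs from $\calU$ by at most $Cn_*D^9g=o(1)$. \qed

\subsection{States with One Excitation}

Let $|\vac\rangle=\bigotimes_j|0_j\rangle$, and let $|j\rangle$ be obtained from it by exciting cell $j$ to $|1_j\rangle$. Since $F(G)$ is block diagonal, $|\vac\rangle$ is an eigenvector of $F(G)$. Call the eigenvalue $e(G)$, and put $E_{\vac}=\sum_Ge(G)$. The operator $F(G)-e(G)$ vanishes on the ground state of $H_{\supp G}$, so it is bounded below by $-2D\|F(G)\|H_{\supp G}$. By (\ref{sum}),
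\begin{equation}
H_0+F-E_{\vac}\ge\tfrac12H_0. \label{gs}
\end{equation}

The operator $F(G)-e(G)$ annihilates $|j\rangle$ for $j\notin\supp G$, and it preserves the span of the $|j\rangle$ with $j\in\supp G$. Therefore $H_0+F-E_{\vac}$ acts on the span of all the $|j\rangle$ as a real symmetric $N\times N$ matrix $M(s)$. Write $\|Q\|_1=\sum_{j,k}|Q_{jk}|$.

\begin{proposition}\label{eff}
On $[1,N]$ we have
\begin{equation}
M(s)=\omega+\hat g\Big(T+\varepsilon\,\mathrm{diag}(s)+\sum_{S\subset[1,N]}Q_S\Big). \label{M}
\end{equation}
Each $Q_S$ is real, symmetric, supported on $S\times S$, and depends only on the signs in $S$. Moreover,
\begin{equation}
\eta\equiv\max_j\sum_{S\ni j}(1+\diam S)^\beta\max_s\|Q_S\|_1=o(1). \label{eta}
\end{equation}
\end{proposition}

\textit{Proof.} The contribution of $H_0$ is given by (\ref{tuned}), and that of the one-link graphs by (\ref{first}). Their error terms go into $Q_{\{j\}}$ and $Q_{\{j,k\}}$. A graph with $|G|\ge2$ contributes to $M$ a matrix with $\|\cdot\|_1\le2(n_*+1)^2\|F(G)\|$, which we include in $\hat gQ_{\supp G}$. By (\ref{sum}), these graphs add $O(D(D^9g)^2/g)=o(1)$ to $\eta$. \qed

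\section{Choice of Signs}\label{s5}

The errors $Q_S$ are small, but $N$ is larger than any power of $1/g$, so they cannot be neglected. We show that the signs can compensate for them, uniformly in $N$. This section uses nothing about the model beyond the form of (\ref{M}).

Regard $T$ as a convolution on $\mathbb Z$, with symbol $\hat T(\theta)=2\sum_{r\ge1}r^{-\alpha-2}\cos r\theta$. For $0<\theta<\pi$,
\[
-\hat T'(\theta)=2\sum_{r\ge1}\frac{\sin r\theta}{r^{\alpha+1}}
=\frac2{\Gamma(\alpha+1)}\int_0^\infty\frac{t^\alpha e^{-t}\sin\theta}{|1-e^{-t+i\theta}|^2}\,dt>0.
\]
Put $k=\pi/4$, $E=\hat T(k)$ and $\vel=-\hat T'(k)$.

\begin{proposition}\label{signs}
For each $\delta>0$ there are $\varepsilon\in(0,\frac14]$ and $N_0$ with the following property. Let $N\ge N_0$, and let the $Q_S$ be as in Proposition \ref{eff}, with $\eta\le\varepsilon^2$. Then there are signs $s$ and a unit vector $f$ supported in $[1,N/4]$ such that
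\begin{equation}
\big\|1_{(3N/4,N]}\,e^{-itM(s)}f\big\|\ge1-\delta,\qquad t=\frac{3N}{4\vel g}. \label{arrive}
\end{equation}
\end{proposition}

The proof occupies the rest of the section. Here $o(1)$ refers to $\varepsilon\to0$, uniformly in $N$, $s$ and the $Q_S$. Let $e_{jj}$ be the projection onto site $j$, and define operators on $\mathbb Z$ by
\[
P^{(n)}=\varepsilon\sum_{j=1}^ns_je_{jj}+\sum_{S\subset[1,n]}Q_S,\qquad0\le n\le N.
\]
Then $P^{(n)}$ depends only on $s_1,\dots,s_n$, and its norm on $\ell^\infty$ is at most $2\varepsilon$. From (\ref{eta}), arguing as in (\ref{cut}), we have for $m<n$
\begin{equation}
\sum_{j\le m}\sum_l\big|(P^{(n)}-P^{(m)})_{jl}\big|\le C\varepsilon^2,\qquad
\big\|P^{(n)}-P^{(n-1)}-\varepsilon s_ne_{nn}\big\|_1\le\varepsilon^2. \label{Pn}
\end{equation}
An \emph{$n$-solution} is a bounded sequence $u$ on $\mathbb Z$ with $(T+P^{(n)}-E)u=0$. Solutions are real until Section \ref{s53}.

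\subsection{Amplitudes and Wronskians}

Since $T$ has infinite range, we need a substitute for transfer matrices. Write $\hat T(\theta)-E=(2\cos\theta-2\cos k)\,\hat q(\theta)$. The identity
\[
\frac{\cos r\theta-\cos rk}{\cos\theta-\cos k}=\sum_{|l|<r}\frac{\sin(r-|l|)k}{\sin k}\,e^{il\theta}
\]
shows that $\hat q$ is the symbol of an even kernel $q\in\ell^1$. It is strictly positive, and $\hat q(k)=\vel/(2\sin k)$. By Wiener's lemma, $q$ has a convolution inverse $q^{-1}\in\ell^1$.

If $u$ is an $n$-solution, then $\psi=q*u$ satisfies
\begin{equation}
\psi_{j+1}+\psi_{j-1}-2\cos k\,\psi_j=-(P^{(n)}u)_j. \label{psi}
\end{equation}
Put $\xi_j=(\cos kj,\sin kj)$ and $\xi_j^\perp=(-\sin kj,\cos kj)$. Define the \emph{amplitude} $a_j\in\mathbb R^2$ by requiring $\psi_l=\hat q(k)\,a_j\cdot\xi_l$ for $l=j,j+1$. Then $|a_j|\le C\|u\|_\infty$, and (\ref{psi}) becomes
\begin{equation}
a_j-a_{j-1}=-\frac2\vel(P^{(n)}u)_j\,\xi_j^\perp. \label{amp}
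\end{equation}
So $a_j$ is constant for $j\le0$ and for $j\ge n$, and
$|a_j-a_m|\le C\|u\|_\infty\min\{1,\varepsilon|j-m|\}$.
Convolving with $q^{-1}$, we find that for each fixed $r$,
\begin{equation}
\max_{|j-m|\le r}|u_j-a_m\cdot\xi_j|\le o(1)\|u\|_\infty, \label{local}
\end{equation}
uniformly in $m$. The left side also tends to zero as $m\to\pm\infty$.

For two bounded sequences define the Wronskian
\[
\mathcal W_m(u,u')=\sum_{j\le m<l}T_{jl}(u_ju'_l-u_lu'_j).
\]
The sum converges absolutely because $\alpha>0$, and
\begin{equation}
\mathcal W_m-\mathcal W_{m-1}=u_m(Tu')_m-u'_m(Tu)_m. \label{green}
\end{equation}
For $u_j=a\cdot\xi_j$ and $u'_j=a'\cdot\xi_j$ it equals $\frac\vel2\,a\wedge a'$, where $\wedge$ is the determinant. Hence (\ref{local}) gives, for an $n$-solution $u$ and an $n'$-solution $u'$,
\begin{equation}
\mathcal W_m(u,u')=\tfrac\vel2\,a_m\wedge a'_m+o(1)\|u\|_\infty\|u'\|_\infty, \label{wr}
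\end{equation}
with no error in the limits $m\to\pm\infty$.

\subsection{The Inductive Step}

Fix $\delta'\in(0,1)$. We choose the signs so that, for small $\varepsilon$, the following hold for all $n\le N$.
\begin{itemize}
\item[(A)] For each $a_0\in\mathbb R^2$ there is exactly one $n$-solution with this amplitude at $0$, and $\|u\|_\infty\le3|a_0|$.
\item[(B)] The matrix $Z_n$ defined by $a_n=Z_na_0$ satisfies $\mathcal F_n\equiv\mathrm{tr}\,Z_nZ_n^{\mathrm{tr}}\le2+\delta'$.
\end{itemize}
By (\ref{green}) and the symmetry of $P^{(n)}$, two $n$-solutions have the same Wronskian at $\pm\infty$. So $\det Z_n=1$, and (B) gives $\|Z_n^{\pm1}\|\le2$. Both statements are clear for $n=0$. Assume them for all $m<n$.

We first prove (A), for either value of $s_n$. Let $u$ be an $n$-solution. For $0\le m<n$ and a unit vector $b$, let $u'$ be the $m$-solution with $a'_m=b$. Then $a_0'=Z_m^{-1}b$ and $\|u'\|_\infty\le6$. The Wronskian at $-\infty$ is $\frac\vel2(Z_ma_0)\wedge b$. Since $P^{(m)}$ is symmetric and supported in $[1,m]$, (\ref{green}) gives
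\begin{equation}
\mathcal W_{m'}(u,u')-\tfrac\vel2(Z_ma_0)\wedge b=\sum_{j\le m'}u'_j\big((P^{(n)}-P^{(m)})u\big)_j,\qquad m'\ge m. \label{compare}
\end{equation}
Take $m'=m$ and use (\ref{Pn}) and (\ref{wr}). As $b$ is arbitrary,
\begin{equation}
|a_m-Z_ma_0|\le o(1)\|u\|_\infty,\qquad0\le m<n. \label{track}
\end{equation}
Also $a_n-a_{n-1}=O(\varepsilon)\|u\|_\infty$. Now (\ref{local}) yields $\|u\|_\infty\le2|a_0|+o(1)\|u\|_\infty$, which proves uniqueness and the bound in (A). For existence, we must solve
\[
(q*u)_j=\hat q(k)\,a_0\cdot\xi_j-\sum_{l<j}\frac{\sin k(j-l)}{\sin k}(P^{(n)}u)_l
\]
in $\ell^\infty$. This is a finite-rank perturbation of an invertible equation, so uniqueness implies existence.

Next take $m=n-1$ and $m'\to\infty$ in (\ref{compare}), with $|a_0|=1$. By (\ref{Pn}), (\ref{local}) and (\ref{track}),
\[
\tfrac\vel2\big((Z_n-Z_{n-1})a_0\big)\wedge b
=\varepsilon s_nu_nu'_n+O(\varepsilon^2)
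=\varepsilon s_n(\xi_n\cdot Z_{n-1}a_0)(\xi_n\cdot b)+o(\varepsilon).
\]
Since $\xi_n\cdot b=-\xi_n^\perp\wedge b$, this says that
\begin{equation}
Z_n=\Big(1-\frac{2\varepsilon s_n}\vel\,\xi_n^\perp\xi_n^{\mathrm{tr}}\Big)Z_{n-1}+o(\varepsilon). \label{Z}
\end{equation}
Choose $s_n$ to be the sign of $\xi_n\cdot Z_{n-1}Z_{n-1}^{\mathrm{tr}}\xi_n^\perp$, with either choice if this vanishes. Then
\begin{equation}
\mathcal F_n=\mathcal F_{n-1}-\frac{4\varepsilon}\vel\big|\xi_n\cdot Z_{n-1}Z_{n-1}^{\mathrm{tr}}\xi_n^\perp\big|+o(\varepsilon). \label{F}
\end{equation}
For a positive $2\times2$ matrix $Y$ with determinant 1 and trace $\mathcal F$, there is an angle $\theta$ such that
$|\xi_j\cdot Y\xi_j^\perp|=\frac12\sqrt{\mathcal F^2-4}\,|\sin(2kj-\theta)|$ for all $j$.
As $2k=\pi/2$, two consecutive values of $|\sin(2kj-\theta)|$ add up to at least 1. Using (\ref{F}) twice, and $Z_{n-1}=Z_{n-2}+O(\varepsilon)$, we obtain for $n\ge2$
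\[
\mathcal F_n\le\mathcal F_{n-2}-\frac{2\varepsilon}\vel\sqrt{\mathcal F_{n-2}^2-4}+o(\varepsilon).
\]
If $\mathcal F_{n-2}\ge2+\delta'/2$, this gives $\mathcal F_n\le\mathcal F_{n-2}$ for small $\varepsilon$. Otherwise $\mathcal F_n\le2+\delta'/2+o(\varepsilon)$. Finally, $\mathcal F_1\le2+o(\varepsilon)$. This proves (B) and completes the induction.

\subsection{The Wave Packet}\label{s53}

Let $P=P^{(N)}$, and let $u$ be the complex $N$-solution with $a_0=(1,-i)$, so that $a_0\cdot\xi_j=e^{-ikj}$. By (B), each $Z_m$ is within $C\sqrt{\delta'}$ of a rotation, and a rotation multiplies $a_0$ by a phase. So (\ref{local}) and (\ref{track}) give, uniformly in $j$,
\begin{equation}
|u_j|=1+O(\delta''),\qquad\sum_lT_{jl}(l-j)u_l=-i\vel u_j+O(\delta''), \label{velocity}
\end{equation}
where $\delta''=\sqrt{\delta'}+o(1)$. Here we used the convergence of $\sum_r r^{-\alpha-1}$.

Fix a smooth $\chi$ with compact support in $(0,\frac14)$ and $\int|\chi|^2=1$. For $0\le t\le3N/(4\vel)$ put
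\[
f_j(t)=N^{-1/2}e^{-iEt}\chi_ju_j,\qquad\chi_j=\chi\big((j-\vel t)/N\big).
\]
This vector is supported in $[1,N]$. It starts in $[1,N/4]$ and ends in $(3N/4,N]$. Since $u$ is a solution,
\[
\big((T+P-E)\chi u\big)_j=\sum_l(T+P)_{jl}(\chi_l-\chi_j)u_l.
\]
By (\ref{eta}), the part with $P$ is $O(\varepsilon^2/N)$. In the part with $T$, replace $\chi_l-\chi_j$ by its linear approximation. The error is at most $C\sum_rr^{-\alpha-2}\min\{r/N,r^2/N^2\}$, which is below $\delta''/N$ for large $N$. By (\ref{velocity}), the main term is $-i\vel N^{-1}\chi'u_j$, and this equals $(i\partial_t\chi_j)u_j$. Therefore, in $\ell^2([1,N])$,
\[
\|(i\partial_t-T-P)f(t)\|\le C\delta''/N,\qquad\|f(t)\|=1+O(\delta'').
\]
By Duhamel's formula, the exact evolution of $f(0)$ under $T+P$ on $[1,N]$ stays within $C\delta''$ of $f(t)$. Choose $\delta'$ small, then $\varepsilon$ small, and then $N_0$ large. By (\ref{M}), this proves (\ref{arrive}) with $f=f(0)/\|f(0)\|$ when $\hat g>0$. When $\hat g<0$ we take the complex conjugate of this vector, using that $T+P$ is real. This completes the proof of Proposition \ref{signs}. \qed

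\section{Conclusion of Proof}\label{s6}

Apply Proposition \ref{signs} with $\delta/2$ in place of $\delta$. This fixes $\varepsilon$ independently of $R$. By Proposition \ref{eff}, its hypotheses hold for large $R$. Take $s$ and $f$ as given there, and put $t_R=3N/(4\vel g)$. By (\ref{scales}), (\ref{rho}) and (\ref{sizes}),
\[
t_R\le CR\,\ell^{\alpha+1}\le R\exp\big(C(\log\log R)^{8d+12}\big),
\]
which implies (\ref{time}), also in the original units. Define
\[
\Psi_0=\calU^*|\vac\rangle,\qquad\Psi_1=\calU^*\sum_jf_j|j\rangle.
\]

\subsection{Return to the Lattice}

We must check that the particles stay in their boxes under the true dynamics. Let $\iota$ be the isometry that sends a configuration $(x_z)$ to the state $\prod_zc^*_{x_z}|\varnothing\rangle$, with the traps in order from left to right. Apart from an additive constant, $H\iota$ and $\iota\bfH$ differ only by the hops that leave a box. If $\chi_z^\partial$ is the indicator of $|x_z-z|_\infty=D$, then
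\begin{equation}
\|(H\iota-\iota\bfH)\Psi'\|\le2d\sum_z\|\chi_z^\partial\Psi'\| \label{leak}
\end{equation}
for every $\Psi'$. This holds for either statistics and for any $\Lambda\supset\Lambda_{3R}$.

\begin{proposition}\label{stay}
For $i=0,1$ and $|t|\le R^2$, the vectors $e^{-itH}\iota\Psi_i$ and $\iota e^{-it\bfH}\Psi_i$ agree up to a common phase and an error $O(R^{-6})$.
\end{proposition}

\textit{Proof.} Let $E_*$ be the lowest eigenvalue of $\bfH$, and let $\Pi$ be its spectral projection for $(-\infty,E_*+3\omega_*]$. By (\ref{nf}) and (\ref{gs}), $E_*\ge E_{\vac}-R^{-10}$. On the invariant subspace spanned by $|\vac\rangle$ and the $|j\rangle$, the operator $H_0+F$ is at most $E_{\vac}+2\omega_*$. By (\ref{nf}) and the estimate explained after (\ref{A}), applied with a gap $\omega_*/2$,
\begin{equation}
\|(1-\Pi)\Psi_i\|\le CR^{-10}/\omega_*\le R^{-9}. \label{low}
\end{equation}

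Fix a trap $z$. In (\ref{bfH}), replace $x_z$ by $z$ in all interaction terms. This changes $\bfH$ by at most $p^2$ and leaves $h_z+\bfH'$, where $\bfH'$ acts on the other particles. Let $E'$ be the lowest eigenvalue of $\bfH'$. By (\ref{both}), $E_*\le E'+C/L$, and
\[
\bfH+w(x_z-z)\ge E'+\kappa-p^2\ge E_*+3\omega_*+\kappa/2.
\]
Lemma \ref{CT} gives $\|\chi_z^\partial\Pi\|\le C\kappa^{-1}e^{-c\kappa D}\le R^{-9}$. Together with (\ref{low}), this shows that $\|\chi_z^\partial e^{-it\bfH}\Psi_i\|\le2R^{-9}$ for all $t$. There are fewer than $R$ traps, so (\ref{leak}) and Duhamel's formula finish the proof. \qed

\subsection{Sending and Receiving}

\textit{Proof of Theorem \ref{main}.} Let $X$ be the union of the boxes of the cells $j\le N/4$, and $Y$ that of the cells $j>3N/4$. The first coordinate of every site of cell $j$ lies in $[j\ell-D,(j+\frac12)\ell]$. Hence $\mathrm{dist}(X,Y)\ge N\ell/2\ge R$. The number of sites in all the boxes is at most $N(2I+3)(2D+1)^d\le R$.

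On the first tensor factor in (\ref{factor}), let $\tilde A$ be a unitary that maps the unexcited state to the state with one excitation and wave function $f$. On the third factor, let $\tilde B$ be the projection onto the orthogonal complement of the unexcited state. Put
\[
A_X=\calU_1^*\tilde A\,\calU_1,\qquad B_Y=\calU_3^*\tilde B\,\calU_3.
\]
By (\ref{factor}), $A_X\Psi_0=\Psi_1+o(1)$ and $B_Y=\calU^*\tilde B\,\calU+o(1)$. By (\ref{nf}), we may compute $\calU e^{-it_R\bfH}\calU^*$ from $H_0+F$, with an error at most $R^{-8}$. Under that evolution $|\vac\rangle$ is stationary, and $f$ evolves by $M(s)$. So (\ref{arrive}) gives
\[
\|B_Ye^{-it_R\bfH}\Psi_0\|=o(1),\qquad\|B_Ye^{-it_R\bfH}\Psi_1\|\ge1-\delta/2-o(1).
\]

The first tensor factor is the subspace of the Fock space of $X$ with one particle in each box. Extend $A_X$ by the identity on its orthogonal complement. Extend $B_Y$ by zero in the same way. The extended operators conserve particle number. In particular they are even, so they commute with $\iota$ for fermions as well. With $\Psi=\iota\Psi_0$, Proposition \ref{stay} now gives (\ref{signal}). The probability bound is (\ref{prob}). \qed

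\medskip
\textit{Remark.} The operator $\calU_3$ is the rotation that Proposition \ref{rot} produces for the cells of $Y$ alone. By the analogue of (\ref{gs}) for these cells, $1-B_Y$ is their ground state projection on the third tensor factor, up to $O(R^{-9})$. The receiver thus detects the arrival of an amount of energy close to $\omega_*\asymp(\log\log R)^{-8}$, which was deposited in $X$. No particle travels between the two regions.

\medskip
\textit{Proof of Corollary \ref{cor}.} Averaging an operator $O$ over conjugation by the Pauli group at a site $x$ changes it by at most $\frac14\sum_{\sigma_x}\|[O,\sigma_x]\|$. After averaging at every site of $X$, it commutes with $A_X$. Hence
$\|[O,A_X]\|\le\sum_{x\in X}\sum_{\sigma_x}\|[O,\sigma_x]\|$.
Use this once for $X$ and once for $Y$, with $\delta=\frac14$. On the event of Theorem \ref{main},
\[
\tfrac12\le\sum_{x\in X,\ y\in Y}\ \sum_{\sigma_x,\sigma'_y}\|[\sigma'_y(t_R),\sigma_x]\|.
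\]
The sets $X,Y$ lie in two nonrandom tubes of radius $D$ about the first axis. The tubes are at least $R$ apart, and each has at most $CRD^{d-1}$ sites. Extend the sums to the tubes, take expectations, and select the largest term. This gives (\ref{single}). The last assertion follows because $t_R\le R^{1+o(1)}$. \qed

\begin{footnotesize}
\begin{thebibliography}{99}
\bibitem{AW} M. Aizenman and S. Warzel. Localization bounds for multiparticle systems. \emph{Commun. Math. Phys.} 290 (2009), 903--934.
\bibitem{AW2} M. Aizenman and S. Warzel. Complete dynamical localization in disordered quantum multi-particle systems. arXiv:0909.5432.
\bibitem{Baldwin} C. L. Baldwin, A. Ehrenberg, A. Y. Guo and A. V. Gorshkov. Disordered Lieb--Robinson bounds in one dimension. \emph{PRX Quantum} 4 (2023), 020349.
\bibitem{Borgnia} D. S. Borgnia, M. Faust, A. V. Gorshkov, J. K. Jiang, W. Liu, J. E. Moore, P. Sala, L. Shou and M. Sonner. Many-body localization in one-dimensional spin chains. arXiv:2612.43760.
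\bibitem{Burin} A. L. Burin. Energy delocalization in strongly disordered systems induced by the long-range many-body interaction. arXiv:cond-mat/0611387.
\bibitem{Chandran} A. Chandran, A. Pal, C. R. Laumann and A. Scardicchio. Many-body localization beyond eigenstates in all dimensions. \emph{Phys. Rev. B} 94 (2016), 144203.
\bibitem{CS} V. Chulaevsky and Y. Suhov. Multi-particle Anderson localisation: induction on the number of particles. \emph{Math. Phys. Anal. Geom.} 12 (2009), 117--139.
\bibitem{DT} D. Damanik and S. Tcheremchantsev. Power-law bounds on transfer matrices and quantum dynamics in one dimension. \emph{Commun. Math. Phys.} 236 (2003), 513--534.
\bibitem{Datta} N. Datta, R. Fern\'andez, J. Fr\"ohlich and L. Rey-Bellet. Low-temperature phase diagrams of quantum lattice systems. II. \emph{Helv. Phys. Acta} 69 (1996), 752--820.
\bibitem{Deng} X. Deng, G. Masella, G. Pupillo and L. Santos. Universal algebraic growth of entanglement entropy in many-body localized systems with power-law interactions. \emph{Phys. Rev. Lett.} 125 (2020), 010401.
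\bibitem{DGHP} W. De Roeck, L. Giacomin, F. Huveneers and O. Prosniak. Absence of normal heat conduction in an interacting disordered quantum chain. arXiv:2408.04338.
\bibitem{DHH} W. De Roeck, A. Hannani and F. Huveneers. A proof of many-body localization from the limited level attraction assumption. arXiv:2612.37679.
\bibitem{DH} W. De Roeck and F. Huveneers. Stability and instability towards delocalization in many-body localization systems. \emph{Phys. Rev. B} 95 (2017), 155129.
\bibitem{EK} A. Elgart and A. Klein. Many-body localization for the random XXZ spin chain in fixed energy intervals. arXiv:2602.01441.
\bibitem{FW} M. Fauser and S. Warzel. Multiparticle localization for disordered systems on continuous space via the fractional moment method. arXiv:1402.5832.
\bibitem{FA} L. Fleishman and P. W. Anderson. Interactions and the Anderson transition. \emph{Phys. Rev. B} 21 (1980), 2366--2377.
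\bibitem{Forster} T. F\"orster. Zwischenmolekulare Energiewanderung und Fluoreszenz. \emph{Ann. Phys.} 437 (1948), 55--75.
\bibitem{Gornyi} I. V. Gornyi, A. D. Mirlin, D. G. Polyakov and A. L. Burin. Spectral diffusion and scaling of many-body delocalization transitions. \emph{Ann. Phys.} 529 (2017), 1600360.
\bibitem{HSS} E. Hamza, R. Sims and G. Stolz. Dynamical localization in disordered quantum spin systems. \emph{Commun. Math. Phys.} 315 (2012), 215--239.
\bibitem{ImbrieJ} J. Z. Imbrie. Multi-scale Jacobi method for Anderson localization. \emph{Commun. Math. Phys.} 341 (2016), 491--521.
\bibitem{ImbrieM} J. Z. Imbrie. On many-body localization for quantum spin chains. \emph{J. Stat. Phys.} 163 (2016), 998--1048.
\bibitem{KS} T. Kuwahara and K. Saito. Strictly linear light cones in long-range interacting systems of arbitrary dimensions. \emph{Phys. Rev. X} 10 (2020), 031010.
\bibitem{Lifshitz} I. M. Lifshitz. The energy spectrum of disordered systems. \emph{Adv. Phys.} 13 (1964), 483--536.
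\bibitem{Pino} M. Pino. Entanglement growth in many-body localized systems with long-range interactions. \emph{Phys. Rev. B} 90 (2014), 174204.
\bibitem{Remling} C. Remling. The absolutely continuous spectrum of one-dimensional Schr\"odinger operators with decaying potentials. \emph{Commun. Math. Phys.} 193 (1998), 151--170.
\bibitem{Yao} N. Y. Yao, C. R. Laumann, S. Gopalakrishnan, M. Knap, M. M\"uller, E. A. Demler and M. D. Lukin. Many-body localization in dipolar systems. \emph{Phys. Rev. Lett.} 113 (2014), 243002.
\end{thebibliography}
\end{footnotesize}
\end{document}
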